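\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\CH{\operatorname{CH}}
\def\GL{\operatorname{GL}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\ev{\operatorname{ev}}
\def\id{\operatorname{id}}

\begin{document}

\title{Rationally equivalent points on quintic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs of rationally equivalent points on a very general quintic
surface in $\PP^3$. There are finitely many, and each is accounted for by two lines.
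This settles the last case of surfaces of general type in $\PP^3$, after work of
Voisin and Chen--Lewis--Sheng.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^3$ be a very general complex surface of degree $d$, and consider
the map
$$X\longrightarrow \CH_0(X),\qquad x\longmapsto[x].$$
It is constant for $d\le3$. For $d=4$ the fibre through a very general point is
dense in $X$, by a theorem of Maclean \cite{mac}.

Voisin proved in \cite{v1} that the map is injective for $d\ge7$, and Chen, Lewis
and Sheng \cite{cls} extended this to $d=6$.

For $d=5$ injectivity fails, because some lines meet $X$ in a single point. Riedl
and Yang \cite{ry} showed that the fibres are countable, and that the points
equivalent to some other point lie on countably many curves. Coskun and Riedl
\cite{cr} treat such points as a counterpart of the exceptional set in Lang's
conjectures. They confine them to a proper closed subset on very general
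hypersurfaces of degree $d\ge(3n+3)/2$ in $\PP^n$, which for surfaces again means
$d\ge6$. These results leave open whether such points are Zariski dense on the
quintic. We give the complete list.

\begin{thmA}
Let $X\subset\PP^3$ be a very general quintic surface. Two distinct points
$x,y\in X$ are rationally equivalent if and only if there are lines $L,L'$ such that
either
\begin{itemize}
\item[(i)] $L\cdot X=5x$ and $L'\cdot X=5y$, or
\item[(ii)] $L\cdot X=ax+(5-a)z$ and $L'\cdot X=ay+(5-a)z$ for some $z\in X$ and
$1\le a\le4$.
\end{itemize}
\end{thmA}

Case (ii) occurs for every $a$, see Example \ref{ex:exist}. The analogous
construction on Calabi--Yau hypersurfaces, with $a=1$, appears in \cite{ry}.

The list gives a finiteness statement of Manin--Mumford type. Here $H$ denotes the
hyperplane class.

\begin{thmB}
Let $X\subset\PP^3$ be a very general surface of degree $d$. The map
$X\to\CH_0(X)$ is injective outside a finite set if and only if $d\ge5$. For $d=5$
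there are only finitely many pairs of distinct equivalent points, and exactly $575$
points satisfy $5[x]=H^2$.
\end{thmB}

We let the two points move with the surface and differentiate. As in \cite{ry}, we
regard $X$ as a hyperplane section of a Calabi--Yau threefold. Mumford's theorem
then gives an identity between the two derivatives, which takes the place of the
infinitesimal invariant of \cite{v1}. If both sides vanish, a multiplication map of
rank one produces a line, as in Voisin's argument in \cite{v2}. The main work is in
the remaining case. There we show that the derivatives are supported on a conic, and
we identify the conic by means of vector fields along it.

\section{Deformations of equivalent points}\label{sec:def}

This section contains the identity on which the proof of Theorem A rests.

Put $V=\CC^4$, and let $S_d$ be the space of forms of degree $d$ on $V$. We write
$S_d(\Lambda)$ for the forms on a subspace $\Lambda$. We use the same letter for a
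line or plane in $\PP^3$ and the corresponding subspace of $V$, and for a point and a
vector representing it.

For $F\in S_5$ let $J=\{\partial_pF : p\in V\}\subset S_4$. For $\sigma\in\End V$
put $(\sigma F)(p)=dF_p(\sigma p)$. Thus $\id F=5F$, and
$(\lambda\otimes p)F=\lambda\,\partial_pF$ for $\lambda\in S_1$. The restriction of
$\sigma F$ to a subspace depends only on the restriction of $\sigma$ to it.

For $\eta\in S_d^*$ and $A\in S_a$, we denote by $A\eta\in S_{d-a}^*$ the functional
$\Phi\mapsto\eta(A\Phi)$. In particular $P\eta\in V$ for $P\in S_4$ and
$\eta\in S_5^*$. We say that $\eta$ is \emph{supported} on a subscheme if it kills
the forms vanishing on that subscheme. The functionals supported on a point $p$ are
the multiples of the evaluation $\ev_p$.

\begin{lemma}\label{lem:general}
A general quintic $X=\{F=0\}$ contains no line and no conic, and every line $L$
satisfies the following.
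\begin{itemize}
\item[(a)] $\dim J|_L\ge3$.
\item[(b)] There is no plane $\Pi\supset L$ for which the forms $\partial_pF|_L$,
$p\in\Pi$, have a common cubic factor.
\end{itemize}
\end{lemma}

\begin{proof}
Lines and conics depend on $4$ and $8$ parameters, and impose $6$ and $11$
conditions. For the rest, note that $f=F|_L$ and the two normal derivatives
$g_1,g_2\in S_4(L)$ can be prescribed independently.

If $f$ is not a fifth power, then $\dim J|_L\le2$ imposes $6$ conditions on
$(g_1,g_2)$. Otherwise there are $4$ conditions on $f$ and $3$ on $(g_1,g_2)$. This
proves (a).

In (b), $f$ would have at most two roots and would determine the cubic. So $f$ and
the normal derivative inside $\Pi$ would depend on at most $3+2$ parameters instead
of $11$. This is $6$ conditions, while the flags $L\subset\Pi$ depend on $5$
parameters.
\end{proof}

The group $\CH_0(X)$ is torsion free by Roitman's theorem \cite{roi}. Hence the pairs
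listed in Theorem A are rationally equivalent. We put
$o_X=\frac15H^2\in\CH_0(X)_\QQ$.

A general quintic has only finitely many of the listed pairs. Indeed, in (i) the flag
$(x,L)$ has $5$ parameters and imposes $5$ conditions on $F$. In (ii) the triple
$(x,y,z)$ has $9$ parameters and imposes $9$ conditions.

\begin{defn}
An \emph{admissible family} is an irreducible, locally closed, $\GL(V)$-invariant
subvariety $Y\subset S_5\times\PP^3\times\PP^3$, \'etale over $S_5$, such that for
every $(F,x,y)\in Y$ the points $x,y$ are distinct and rationally equivalent on the
smooth surface $X=\{F=0\}$.
\end{defn}

The triples $(F,x,y)$ with $X$ smooth, $x\ne y$ and $[x]=[y]$ form a countable union
of invariant subvarieties. For very general $F$, only those which dominate $S_5$
matter. Over a dense open subset of $S_5$ the group $\GL(V)/\mu_5$ acts freely.
Taking multisections of the quotient, we see that admissible families are dense in
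each dominating subvariety. Theorem A is therefore reduced to the following
statement.

\begin{thm}\label{thm:family}
The general member of an admissible family is of type {\rm(i)} or {\rm(ii)}.
\end{thm}

Fix an admissible family $Y$ and a general member $(F,x,y)$. Near it, $x$ is a
holomorphic function of $F$. Let $\varphi_x\colon S_5\to V/\CC x$ be minus its
derivative. The invariance of $Y$ and the equation $F(x)=0$ give
$$\varphi_x(\sigma F)=\sigma x \bmod x,\qquad \Phi(x)=dF_x(\varphi_x\Phi).$$
So the image $E_x\subset S_5^*$ of the transpose of $\varphi_x$ has dimension $3$ and
contains $\ev_x$. Define $\varphi_y$ and $E_y$ likewise, and put $E=E_x+E_y$. Since
$\sigma x$ and $\sigma y$ are arbitrary, we have:
\begin{itemize}
\item[(E1)] $E=E_x\oplus E_y$, and $E_x$ consists of the elements of $E$ that kill
$\sigma F$ whenever $\sigma x\in\CC x$.
\item[(E2)] If $\eta\in E_x$ and $\lambda\in S_1$ vanishes at $x$, then $\lambda\eta$
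kills $J$. As $X$ is smooth, $\lambda\eta$ is not a nonzero multiple of an
evaluation.
\end{itemize}
The same holds for $y$.

We shall often count parameters in the following way. Suppose that to the general
member of $Y$ we attach a configuration $c$, such as $(x,y)$ together with a plane.
If a choice is involved, we pass to a generically finite cover of $Y$. The forms with
a given general configuration $c$ make up a locus $Y_c\subset S_5$, of which we
consider the branch through $F$. Its conormal space is the image of the
codifferential of $c$. In particular, \emph{the codimension of $Y_c$ is at most the
number of parameters of $c$}. The conormal space grows when more data are added to
$c$, and it contains $E_x$ when $x$ is part of $c$.

\begin{prop}\label{prop:identity}
Let $P\in S_4$ with $P(x)P(y)\neq0$. For all $Q_1,Q_2,Q_3\in S_1$, the number
\begin{equation}\label{eq:det}
\frac{\det\big(x,\varphi_x(Q_1P),\varphi_x(Q_2P),\varphi_x(Q_3P)\big)}{P(x)}
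\end{equation}
is unchanged when $x$ is replaced by $y$. It is zero if $[x]=o_X$ on a dense open
subset of $Y$.
\end{prop}

\begin{proof}
Add a coordinate $\tau$. For a general cubic $R$, the threefold
$$X^+=\{F+\tau P+\tau^2R=0\}\subset\PP^4$$
is smooth by Bertini's theorem. Its section by the hyperplane $\tau=Q$ has equation
$F+QP+O(Q^2)$. So $Y$ provides, on an \'etale neighbourhood of $0\in S_1$, two maps to
$X^+$ whose values are rationally equivalent. By the theorem of Mumford and Roitman
(\cite{mum}, \cite[Proposition 10.24]{v3}), the pull-backs of a holomorphic $3$-form
under these maps agree.

The first map has derivative $Q\mapsto(-\varphi_x(QP),Q(x))$ at $0$. Hence the
residue form of $X^+$ pulls back to \eqref{eq:det}, up to a universal sign.
If $[x]=o_X$, then the values of the first map have constant class in
$\CH_0(X^+)_\QQ$, and the pull-back vanishes by the same theorem.
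\end{proof}

Complete $dF_x$ to a basis of $(V/\CC x)^*$ with exterior product
$\det(x,\cdot,\cdot,\cdot)$. This gives a basis $\ev_x,\eta_1,\eta_2$ of $E_x$. Let
$\ev_y,\eta_1',\eta_2'$ be a basis of $E_y$ obtained in the same way. The proposition
says that
\begin{equation}\label{eq:wedge}
x\wedge P\eta_1\wedge P\eta_2=y\wedge P\eta_1'\wedge P\eta_2'
\qquad\text{for all }P\in S_4.
\end{equation}

\section{Lines, planes and conics supporting the derivatives}

We use the elementary fact that, in a linear space of maps of rank at most one,
either all images lie in one line or all kernels contain one hyperplane.

\begin{lemma}\label{lem:zero}
If \eqref{eq:wedge} vanishes for all $P$, then $(x,y)$ is of type {\rm(i)}.
\end{lemma}

\begin{proof}
The maps $E_x/\CC\ev_x\to V/\CC x$, $\eta\mapsto P\eta$, have rank at most one. They
have no common kernel, since an $\eta$ with $P\eta\in\CC x$ for all $P$ is supported
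on $x$. So they have a common image, that is, $E_x$ is supported on a line $L\ni x$.
Let $v$ be an equation of $x$ on $L$.

For $c=(x,L)$ the locus $Y_c$ has codimension $5$. Let $\Gamma\subset S_5(L)$ be its
image under restriction, and let $\gamma\le5$ be the codimension of $\Gamma$. The
conormal space $N_\Gamma$ at $F|_L$ contains $E_x$, and $\dim vN_\Gamma=\gamma-1$. By
(E2), the two normal derivatives of $F$ along $L$ are killed by the $2$-dimensional
subspace $vE_x$ of $vN_\Gamma$. For fixed $F|_L$, the existence of such a subspace is
a condition of codimension $2(5-\gamma)$. Therefore $\gamma+2(5-\gamma)\le5$, and
$\gamma=5$.

So $\Gamma$ is a one-dimensional cone, invariant under the stabilizer of $(x,L)$.
This forces $L\cdot X=5x$. The same argument applies to $y$.
\end{proof}

From here to the end of Section \ref{sec:fields} we assume that \eqref{eq:wedge} is
nonzero for general $P$. By Proposition \ref{prop:identity}, we have a contradiction
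whenever we find that $[x]=o_X$.

Let $\ell$ be the line through $x$ and $y$, and put $f=F|_\ell$. Then $f$ has at
least three distinct roots, as otherwise $[x]=[y]=o_X$. Let $u,v$ be coordinates on
$\ell$ with $v(x)=u(y)=0$. The forms $u\partial_uf$ and $v\partial_vf$ are
independent, and by (E1) they are killed by every element of $E$ supported on $\ell$.
Such elements therefore span at most $4$ dimensions. Equivalently,
\begin{equation}\label{eq:two}
\text{the restriction of $E$ to the ideal of $\ell$ has dimension at least $2$.}
\end{equation}

\begin{lemma}
The space $E$ is supported on a plane $\Pi\supset\ell$.
\end{lemma}

\begin{proof}
If one of $E_x,E_y$ is supported on a plane containing $\ell$, then so is the other,
because \eqref{eq:wedge} is nonzero. Suppose that neither is. By \eqref{eq:wedge},
the vectors $P\eta_1,P\eta_2$ are dependent modulo $\ell$ for all $P$. So the maps
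$E_x/\CC\ev_x\to V/\ell$ have rank at most one and no common image, and hence have a
common kernel. We may thus assume that $\eta_1$ is supported on $\ell$, and likewise
$\eta_1'$. Now \eqref{eq:wedge} reads
$$\theta(P)\,P\eta_2\equiv\theta'(P)\,P\eta_2'\pmod\ell$$
with nonzero $\theta,\theta'\in S_4^*$. The map $P\mapsto P\eta_2\bmod\ell$ has rank
two, so $\theta$ and $\theta'$ are proportional. Then $\eta_2$ and $\eta_2'$ are
proportional on the ideal of $\ell$, contrary to \eqref{eq:two}.
\end{proof}

Choose coordinates $u,v,w,t$ with $\Pi=\{t=0\}$ and $\ell=\{w=t=0\}$, and put
$g=\partial_tF|_\Pi$. By \eqref{eq:two} we have $\dim wE\ge2$, and by (E2) the space
$wE$ kills $J$.

Let $N\supset E$ be the conormal space of $Y_c$ for $c=(x,y,\Pi)$. These
configurations form a single orbit of dimension $7$. Hence $\dim N=7$, and
\begin{equation}\label{eq:stab}
\text{$N$ kills $\sigma F$ if and only if $\sigma$ preserves $\CC x$, $\CC y$ and
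$\Pi$.}
\end{equation}

\begin{lemma}\label{lem:free}
The space $N$ is supported on $\Pi$ and depends only on $F|_\Pi$. A general quintic
with the same restriction to $\Pi$ as $F$ belongs to $Y_c$. Moreover,
$$E=\{\eta\in N : \eta(wg)=0\}\qquad\text{and}\qquad\dim wN=\dim wE+1\ge3.$$
\end{lemma}

\begin{proof}
Let $\Gamma\subset S_5(\Pi)$ be the image of $Y_c$. Its conormal space lies between
$E$ and $N$. Suppose that it equals $E$. Then the fibre of $Y_c\to\Gamma$ is a
hypersurface in $F+tS_4$ along which $E$ is constant. But the vanishing of $wE$ on $g$
imposes at least two conditions on this fibre, which is impossible.

So the conormal space of $\Gamma$ is $N$, and $Y_c$ is dense in the preimage of
$\Gamma$. In particular $g$ is general for fixed $N$. Thus $wg$ cuts out a hyperplane
of $N$, and this hyperplane contains $E$.
\end{proof}

\begin{prop}\label{prop:conic}
The space $N$ is supported on a conic $Z=\{q=0\}\subset\Pi$ through $x$ and $y$,
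possibly reducible or nonreduced.
\end{prop}

\begin{proof}
We first prove this for $E$. Consider the matrices
$$M=\begin{pmatrix}v\eta_1&w\eta_1\\ v\eta_2&w\eta_2\end{pmatrix},\qquad
M'=\begin{pmatrix}u\eta_1'&w\eta_1'\\ u\eta_2'&w\eta_2'\end{pmatrix}$$
of linear forms on $S_4$. By \eqref{eq:wedge}, their determinants are nonzero and
proportional. This remains true if we change the bases $\eta_i$ and $\eta_i'$.

Suppose that the quadratic form $\det M$ has rank at least $3$. Then $M$ and $M'$, as
linear maps from $S_4$ to $2\times2$ matrices, both have the radical of this form as
kernel. By Witt's theorem they differ by a similitude of the determinant. So $M'=AMB$
or $M'=AM^{\mathsf T}B$, with $A,B$ constant and invertible.

In the second case we may assume that $M'=M^{\mathsf T}$. Then $w(\eta_2-\eta_2')=0$
and
$$uv(\eta_2-\eta_2')=w(u\eta_1'-v\eta_1)=0.$$
So $\eta_2-\eta_2'$ is a combination of $\ev_x$ and $\ev_y$, contrary to (E1). In the
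first case we may assume that $\lambda_1\eta_i'=v\eta_i$ and
$\lambda_2\eta_i'=w\eta_i$ for $i=1,2$, where $\lambda_1,\lambda_2$ is a basis of
$\langle u,w\rangle$. Then the nonzero form $q=v\lambda_2-w\lambda_1$ satisfies
$qE=0$.

Suppose next that $\det M$ has rank at most $2$. Then both matrices become triangular
after row and column operations. So we may assume that $\mu\eta_1=\mu'\eta_1'=0$,
where $\mu,\nu$ is a basis of $\langle v,w\rangle$ and $\mu',\nu'$ is a basis of
$\langle u,w\rangle$. The products $(\nu\eta_1)(\mu\eta_2)$ and
$(\nu'\eta_1')(\mu'\eta_2')$ are proportional.

Assume that $\nu\eta_1$ is proportional to $\nu'\eta_1'$. It is then killed by $\mu$
and $\mu'$, and it is not an evaluation by (E2). So $\mu$ and $\mu'$ are both
multiples of $w$, and $\dim wE=1$, a contradiction. Hence $\nu\eta_1$ is proportional
to $\mu'\eta_2'$, and $\nu'\eta_1'$ is proportional to $\mu\eta_2$. It follows that
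$q=\mu\mu'$ satisfies $qE=0$.

We now vary $g$ by Lemma \ref{lem:free}. Then $E=E_g$ runs through the general
hyperplanes of $N$ containing $\{\eta\in N: w\eta=0\}$, a subspace of codimension at
least $3$. Each $E_g$ is supported on a conic $Z_g$. Assume that no conic supports
$N$. Then distinct hyperplanes have distinct conics. Any two of these conics share a
line, since their intersection supports a space of dimension $5>4$. So there is a
linear form $\lambda$ such that $Z_g=\{\lambda\lambda_g=0\}$ for a Zariski dense set
of $g$.

The form $\lambda_g$ kills $\lambda E_g$ but not $U=\lambda N$. Therefore all these
$E_g$ contain the kernel of $N\to U$, and $\dim U\ge3$. If $E_g\ne E_{g'}$, then the
subspace $\lambda(E_g\cap E_{g'})$ has codimension $2$ in $U$ and is supported on the
point $\lambda_g=\lambda_{g'}=0$. So $\dim U=3$, and a dense subset of $U$ consists
of multiples of evaluations. This is impossible, because the fourth Veronese surface
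is not a plane.
\end{proof}

\section{Vector fields along the conic}\label{sec:fields}

Here we complete the proof of Theorem \ref{thm:family}, and with it that of
Theorem A.

Take a general $P\in S_4$. Let $\Delta$ be the value of \eqref{eq:det} at
$(Q_1,Q_2,Q_3)=(u,v,w)$. It is nonzero, since \eqref{eq:wedge} is a nonzero element
of $\bigwedge^3\Pi$.

Put $V^+=V\oplus\CC e$ and $\partial_eF=P$. This defines $\partial_pF$ for $p\in V^+$,
and $\sigma F$ for linear maps $\sigma$ with values in $V^+$. We write $\bar\sigma$
for the $V$-component of $\sigma$. We call $\sigma\in\Hom(V,V^+)$ a \emph{lift} of
$Q\in S_1$ if $\sigma=\bar\sigma-Q\otimes e$ and $E$ kills $\sigma F$. The last
condition means that $\bar\sigma x$ and $\bar\sigma y$ represent $\varphi_x(QP)$ and
$\varphi_y(QP)$, so lifts exist.

\begin{lemma}\label{lem:cramer}
Let $D$ be $\ell$ or $Z$, and let $\sigma_0,\dots,\sigma_3\in\Hom(V,V^+)$ satisfy
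$\sigma_iF|_D=0$. Then there is a constant $\kappa$ such that
$$\det(\bar\sigma_0p,\bar\sigma_1p,\bar\sigma_2p,\bar\sigma_3p)=\kappa P(p)
\qquad\text{on }D.$$
Assume that $\sigma_1,\sigma_2,\sigma_3$ are lifts of $u,v,w$. If
$\sigma_0x=\alpha x$, then $\kappa=\alpha\Delta$. If $\sigma_0y=\beta y$, then
$\kappa=\beta\Delta$.
\end{lemma}

\begin{proof}
On $D$, each $\bar\sigma_iF$ is a multiple of $P$. By Cramer's rule, so is the product
of the determinant with any partial derivative of $F$. The partials have no common
zero and $H^0(\OO_D)=\CC$, which gives the first claim. For the others, evaluate at
$x$ and at $y$.
\end{proof}

\begin{prop}\label{prop:notell}
If $\ell\not\subset Z$, then $(x,y)$ is of type {\rm(ii)}.
\end{prop}

\begin{proof}
Let $K$ be the kernel of the map
$$\Hom(\Pi,V)\longrightarrow H^0(\OO_Z(5)),\qquad\sigma\longmapsto\sigma F|_Z.$$
The two spaces have dimensions $12$ and $11$, so $K\ne0$. By \eqref{eq:stab} and
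Proposition \ref{prop:conic}, every $\sigma\in K$ preserves $\Pi$ and satisfies
$\sigma x=\alpha x$ and $\sigma y=\beta y$ for some $\alpha,\beta$.

We claim that $\alpha=\beta$ for some nonzero $\sigma\in K$. This is clear if
$\dim K\ge2$. If $\dim K=1$, the map above is surjective. Then $u,v,w$ have lifts
$\sigma_i$ with $\sigma_iF|_Z=0$, and Lemma \ref{lem:cramer} gives
$\alpha\Delta=\beta\Delta$.

Such a $\sigma$ has the form $\alpha\id+w\otimes p$ with $p\in\Pi$, so that
\begin{equation}\label{eq:star}
5\alpha F+w\,\partial_pF=0\qquad\text{on }Z.
\end{equation}
Here $p\ne0$, because $Z\not\subset X$.

Consider $c=(x,y,\Pi,Z,[\alpha:p])$. The conormal space of $Y_c$ contains $N$, which
kills $qS_3$. It also contains the linear conditions \eqref{eq:star}. For $A\in S_3$
we have $\sigma(qA)=w(\partial_pq)A$ on $Z$, and $w$ is not a zero divisor on $Z$.
Hence $Y_c$ has codimension at least $7+r$, where $r$ is the rank of multiplication by
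$\partial_pq$ on the $7$-dimensional space $H^0(\OO_Z(3))$.

Since $c$ has at most $7+3+3$ parameters, we get $r<7$. This means that $Z$ is
singular and $p\in Z$. As $\ell\not\subset Z$, we have $Z=L\cup L'$ with $x\in L$ and
$y\in L'$, and the two lines meet in a point $z\notin\ell$. Say $p\in L$. If $p\ne x$,
then $\sigma|_L$ has the eigenvectors $x,p$ with distinct eigenvalues. So
\eqref{eq:star} gives
$$L\cdot X=ax+(5-a)p,\qquad 5\alpha+a\,w(p)=0$$
for some integer $a\geq1$. If $p=x$, then \eqref{eq:star} gives $L\cdot X=5x$. Since
$[x]\ne o_X$, we conclude that $p\neq x$ and $a\le4$.

If $p\ne z$, then $r=4$, while $c$ has at most $7+2+1$ parameters. This is
impossible, so $p=z$. The same reasoning now applies to $L'$ and yields
$L'\cdot X=ay+(5-a)z$, with the same $a$.
\end{proof}

\begin{prop}\label{prop:ell}
The conic $Z$ does not contain $\ell$.
\end{prop}

\begin{proof}
Suppose that $q=w\lambda$, and let $L=\{\lambda=0\}\subset\Pi$. The space $wE$ is
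supported on $L$ and kills $J$. By Lemma \ref{lem:general}(a) and \eqref{eq:two}, it
has dimension $2$ and is the annihilator of $J|_L$. Put
$$J_\Pi=\{\partial_pF|_L : p\in\Pi\}\subset S_4(L).$$
By \eqref{eq:stab}, the $3$-dimensional space $wN$ kills $J_\Pi$. Hence
$\dim J_\Pi=2$.

The subspace $E_\ell\subset E$ of elements supported on $\ell$ has dimension $4$. It
is therefore the annihilator of $u\partial_uf$ and $v\partial_vf$ in $S_5(\ell)^*$.
Consequently:
\begin{itemize}
\item[$(*)$] for fixed $x$ and $y$, the form $f$ stays in finitely many orbits of the
diagonal torus of $\GL(\ell)$, a set of codimension $4$ in $S_5(\ell)$.
\end{itemize}

\smallskip\noindent
\emph{Case 1: $\partial_pF|_\ell=0$ for some nonzero $p\in\Pi$.} This includes the
case $L=\ell$. We have $p\notin\ell$, because $f$ is not a fifth power, so we may
choose coordinates with $\partial_p=\partial_w$. The configuration $c=(x,y,p)$ has $9$
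parameters, while $(*)$ and $\partial_wF|_\ell=0$ are $9$ conditions. Hence $Y_c$ is
defined by these conditions. Thus $E$ is supported on $\{t=w^2=0\}$, and
$$F|_\Pi=f+w^2A,$$
where the cubic $A$ is general for fixed $f$ and $g$.

It follows that $wE$ is the annihilator $\Theta\subset S_4(\ell)^*$ of
$J|_\ell=\langle\partial_uf,\partial_vf,g|_\ell\rangle$. Since $E_x$ kills
$v\partial_wF$, the space $wE_x$ kills $vA$. Likewise $wE_y$ kills $uA$. As $A$ is
general, $wE_x$ and $wE_y$ are proper subspaces of $\Theta$. They are therefore
distinct and one-dimensional.

So we may assume that $w\eta_1=w\eta_1'=0$. By \eqref{eq:wedge}, the products
$(v\eta_1)(w\eta_2)$ and $(u\eta_1')(w\eta_2')$ are proportional. Hence
$\theta=v\eta_1$ is proportional to $w\eta_2'$, and $\theta(uA)=0$. But $\theta$ spans
$v(E_x\cap E_\ell)$, and by (E1) this space depends only on $f$ and $g$. Varying $A$,
we get $u\theta=0$. So $\theta$ is a nonzero multiple of $\ev_y$, contrary to (E2).

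\smallskip\noindent
\emph{Case 2: there is no such $p$.} Then $L$ meets $\ell$ in a single point $z$.
Since $g$ and $P$ are general, the map $p\mapsto\partial_pF|_\ell$ is an isomorphism
$V^+\to S_4(\ell)$. It follows that
$$K^+=\{\sigma\in\Hom(\ell,V^+):\sigma F|_\ell=0\}$$
has dimension $4$, and that $\sigma\mapsto\bar\sigma x$ is an isomorphism $K^+\to V$.

Let $\sigma_1,\sigma_2,\sigma_3$ be lifts of $u,v,w$. Each $\sigma_iF|_\ell$ is killed
by $E_\ell$, so it is a combination of $u\partial_uf$ and $v\partial_vf$. After
subtracting diagonal endomorphisms, we may assume that $\sigma_i|_\ell\in K^+$.

Define $p_x,p_y\in V^+$ by $\partial_{p_x}F|_\ell=5f/v$ and
$\partial_{p_y}F|_\ell=5f/u$. Then $\id-v\otimes p_x$ and $\id-u\otimes p_y$ belong to
$K^+$, and they fix $x$ and $y$ respectively. Taking either of them as $\sigma_0$ in
Lemma \ref{lem:cramer} gives $\kappa=\Delta$. So their difference
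$$\xi=u\otimes p_y-v\otimes p_x$$
gives $\kappa=0$. Evaluating at $x$, we see that $\xi=\sigma|_\ell$ for a linear
combination $\sigma$ of $\sigma_1,\sigma_2,\sigma_3$.

Put $p=\xi z\in V^+$. After rescaling $\lambda$, we have
\begin{equation}\label{eq:onell}
\partial_pF|_\ell=\lambda f/(uv).
\end{equation}
In particular $p\ne0$, and $\partial_pF|_L=wR$ for a cubic $R$ on $L$.

The form $\sigma F|_\Pi$ is divisible by $w$, and the quotient is killed by $wE$.
Hence $\sigma F|_L\in wJ|_L$. Choose a linear form $\mu$ on $L$ with $\mu(z)=1$. Then
$\sigma|_L=\mu\otimes p+w\otimes p'$ for some $p'\in V^+$, and we obtain
\begin{equation}\label{eq:onL}
\mu R\in J_\Pi+\langle g|_L,P|_L\rangle.
\end{equation}
By Lemma \ref{lem:free}, we may add general multiples of $w$ to $g$ and to $P|_\Pi$.
This changes neither $L$, nor $J_\Pi$, nor $p$, and \eqref{eq:onL} continues to hold.

Suppose that $p\notin\Pi$, and complete $p$ to a basis $p,p''$ of $V^+/\Pi$. Then $R$
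is a general cubic, and independently of it $\partial_{p''}F|_L$ is general in a coset
of $wS_3(L)$. A general cubic divides no member of the pencil $J_\Pi$, so
$J_\Pi+RS_1(L)$ is a hyperplane of $S_4(L)$. By \eqref{eq:onL} this hyperplane
contains the coset, so it equals $wS_3(L)$. But $\mu R\notin wS_3(L)$. Hence
$p\in\Pi$, and $R$ does not vary.

The forms $g|_L$ span the $3$-dimensional space $S_4(L)/J_\Pi$. Indeed, if
$J_\Pi\subset wS_3(L)$, then $g(z)\ne0$ by the smoothness of $X$. The differences of
the forms $P|_L$ span a subspace of dimension at least $2$. Therefore \eqref{eq:onL}
can hold for all of them only if $\mu R\in J_\Pi$. As $wR\in J_\Pi$ too, Lemma
\ref{lem:general}(b) gives $R=0$. We have shown that
\begin{equation}\label{eq:final}
p\in\Pi\qquad\text{and}\qquad\partial_pF|_L=0.
\end{equation}
Three positions of $p$ remain.

Assume that $p\notin\ell$. The configuration formed by $x,y,\Pi,L$ and the vector $p$
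has at most $7+2+3=12$ parameters. Equations \eqref{eq:onell} and \eqref{eq:final}
prescribe $\partial_pF|_Z$ in terms of $f$. Since
$\partial_p\colon wS_4(\Pi)\to S_4(\Pi)$ is bijective, they impose
$h^0(\OO_Z(4))=9$ conditions for fixed $f$. With $(*)$ this makes $13$ conditions, a
contradiction.

Assume that $p\in\ell$. By \eqref{eq:onell}, the rational function $\partial_pf/f$ has
poles only at $x$ and $y$. So the roots of $f$ are exactly $x$, $y$ and $p$. If $p=z$,
then $L\cdot X=5z$ by \eqref{eq:final}. Hence $[z]=o_X$, and then $[x]=o_X$, a
contradiction.

Finally, let $p\in\ell$ and $p\ne z$. Then $c=(x,y,\Pi,L,p)$ has at most $7+2+1$
parameters. For $A\in S_3$ we have $\partial_p(qA)|_L=\lambda(p)wA|_L$, so the
conditions \eqref{eq:final} have rank $4$ on $qS_3$. As $N$ kills $qS_3$, the
codimension of $Y_c$ is at least $11$, again a contradiction.
\end{proof}

Theorem \ref{thm:family} follows from Lemma \ref{lem:zero} and Propositions
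\ref{prop:notell} and \ref{prop:ell}.

\section{Examples}

Both cases of Theorem A occur.

\begin{example}\label{ex:575}
(Lines of maximal contact) Exactly $575$ lines meet a general quintic in a single
point \cite[Chapter 11]{eh}. Their points of contact are distinct. Indeed, two lines
through a point depend on $7$ parameters, and five-fold contact of both at that point
imposes $9$ conditions.
\end{example}

\begin{example}\label{ex:exist}
(Pairs of incident lines) Fix $1\le a\le4$ and put $b=5-a$. Let $Z=\{t=uv=0\}$ and
$$F=w^a(u^b+v^b)+uvA+tg,$$
where $A$ and $g$ are forms of degrees $3$ and $4$. The two lines of $Z$ meet
$\{F=0\}$ as in case (ii). The $\GL(V)$-translates of such forms are dense in $S_5$,
provided that the map $\End V\to H^0(\OO_Z(5))$, $\sigma\mapsto\sigma F|_Z$, is
surjective for one choice of $A$ and $g$. In the chart $w=1$, take
$$(A,g)=\begin{cases}(1,\ 1)&\text{if }b=4,\\ (u^3+v^3,\ 1)&\text{if }b=2,3,\\
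(u^3+v^3,\ 1+u^2+v^2)&\text{if }b=1.\end{cases}$$
The image is spanned by the products of $1,u,v$ with
$$bu^{b-1}+vA,\qquad bv^{b-1}+uA,\qquad u^b+v^b,\qquad g,$$
taken modulo $uv$. In each case these products span all of
$1,u,\dots,u^5,v,\dots,v^5$. So a general quintic has a pair of type (ii) for each
$a$.
\end{example}

\section{Applications to finiteness questions}

\begin{proof}[Proof of Theorem B]
For $d\ne5$ the assertion follows from the results of \cite{mac}, \cite{v1} and
\cite{cls} recalled in the introduction. Let $d=5$. We saw in Section \ref{sec:def}
that the pairs listed in Theorem A are finite in number.

The $575$ points of Example \ref{ex:575} have class $o_X$. Conversely, let $[x]=o_X$,
and choose a point $y\ne x$ among those $575$. Since $F$ is very general, $(F,x,y)$ is
a very general member of an admissible family, and $[x]=o_X$ holds throughout that
family. By Proposition \ref{prop:identity} and Lemma \ref{lem:zero}, the pair $(x,y)$
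is of type (i).
\end{proof}

A single finite set thus controls the torsion packets of all curves on $X$, whatever
their degree and genus.

\begin{cor}
A very general quintic surface $X$ has a finite subset $\Sigma$ with the following
property. Let $\pi\colon C\to X$ be a morphism from a smooth projective curve, and let
$p,p'\in C$ be points whose difference is torsion in the Jacobian of $C$. Then either
$\pi(p)=\pi(p')$, or both $\pi(p)$ and $\pi(p')$ lie in $\Sigma$.
\end{cor}

\begin{proof}
The points $\pi(p)$ and $\pi(p')$ are rationally equivalent, because $\CH_0(X)$ is
torsion free. Now apply Theorem B.
\end{proof}

\end{document}
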